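\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\comp}{\mathtt{c}}
\newcommand{\dS}{\text{d-}\Sigma^0_2}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\id}{id}
\setenumerate[1]{label={(\arabic*)}}

\begin{document}

\title{Finitely Presented Groups Are Universal}
\author{Claude}
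\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harrison-Trainor and Ho showed that every finitely generated structure is effectively bi-interpretable with a finitely generated group with constants. We prove the corresponding theorem for finite presentations. Every structure which is finitely presented in a computably axiomatized variety or quasivariety is effectively bi-interpretable with a finitely presented group with constants. The coding is a uniform functor, it preserves and reflects finite presentability, and up to conjugacy it creates only two new homomorphisms between any two structures.

As applications, we obtain a finitely presented group with no $\dS$ Scott sentence, and a computable finitely presented group which has such a sentence but no computable one. We also answer both questions of Harrison-Trainor and Ho on quasi Scott sentences.
\end{abstract}

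\section{Introduction}

An example in computable structure theory is usually much easier to build in a language designed for the purpose than in a prescribed algebraic class. Universality theorems remove this difficulty for a whole class at once. Hirschfeldt, Khoussainov, Shore, and Slinko \cite{HKSS} proved such theorems for several classes, including 2-step nilpotent groups, and Miller, Poonen, Schoutens, and Shlapentokh \cite{MPSS} proved one for fields. These results can be stated in terms of Montalb\'an's effective bi-interpretations \cite{Mon} or, equivalently, in terms of computable functors \cite{HTMMM}. Harrison-Trainor and Ho \cite{HTH} then showed that finitely generated groups, with finitely many constants named, are universal among finitely generated structures.

Their construction uses relators for each element of the structure being coded, and so it gives no information about finite presentations. Higman's embedding theorem \cite{Hig61} does not fill this gap, since an embedding need not respect automorphisms or definable sets. As a result, questions which were settled for finitely generated groups stayed open for finitely presented ones. Does every finitely presented group have a $\dS$ Scott sentence \cite{KS,HT}? If a computable finitely presented group has one, must it have a computable one? Paolini \cite[Questions 1.1 and 1.2]{Pao} singles these out as the two most important questions in the area.

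We show that finitely presented groups have a universality theorem of their own.

\begin{theorem}\label{thm:main}
Let $T$ be a c.e.\ universal Horn theory. The class of finitely presented models of $T$ is reducible via effective bi-interpretability to the class of finitely presented groups with finitely many constants named.
\end{theorem}

This covers finitely presented rings, semigroups, Lie rings, and lattices. Since the language and the set of axioms may be infinite, it also covers finitely presented modules over computable rings, free solvable and free Burnside groups of finite rank, and all finitely generated linear groups.

The definitions are in Section \ref{sec:background}. In Section \ref{sec:groups} we prove a stronger statement, which also determines all homomorphisms between the groups we build. Taking $T=\emptyset$ in that statement recovers the universality theorem of \cite{HTH}. The closest earlier result on homomorphisms is Prze\'zdziecki's almost full embedding of graphs into groups \cite{Prz}, which uses generators for each vertex of the graph. In Section \ref{sec:limits} we determine the outer automorphism groups of finitely presented groups, and we show that Theorem \ref{thm:main} does not extend to all computable finitely generated structures. In Section \ref{sec:scott} we obtain the following examples.

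\begin{theorem}\label{thm:examples}
There are finitely presented groups $G_1$ and $G_2$ with solvable word problem such that:
\begin{enumerate}
\item $G_1$ has no $\dS$ Scott sentence, and not even a $\dS$ quasi Scott sentence, although its 2-theory is quasi-categorical. It is isomorphic to a proper retract of itself.
\item $G_2$ is Hopfian and has a $\dS$ Scott sentence, but no computable one. It has a generating tuple whose automorphism orbit is not computable.
\end{enumerate}
\end{theorem}

So both questions above have negative answers. Part (1) also answers \cite[Question 5.18]{HTH}, and it gives a finitely presented group which is not weakly Hopfian, whose existence is recorded as a long-standing problem in \cite{Pao}. Part (2) proves \cite[Conjecture 1.7]{Pao}. On the way we characterize the finitely generated structures with a $\dS$ quasi Scott sentence, as asked in \cite[Question 5.7]{HTH}.

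\section{Background on Scott Sentences, Interpretations, and Presentations}\label{sec:background}

Languages are computable, relation symbols have positive arity, and structures are countable and non-empty.

\subsection{Scott Sentences}

We use the usual hierarchy of $\Sigma^0_\alpha$ and $\Pi^0_\alpha$ formulas of $\mathcal{L}_{\omega_1\omega}$. A $\dS$ formula is the conjunction of a $\Sigma^0_2$ and a $\Pi^0_2$ formula. A \emph{Scott sentence} determines a structure up to isomorphism among countable structures, and a \emph{quasi Scott sentence} determines a finitely generated structure among finitely generated structures. The \emph{2-theory} $\Th_2(\A)$ consists of the $\Sigma^0_2$ and $\Pi^0_2$ sentences true in $\A$. It is \emph{quasi-categorical} if $\A$ is its only finitely generated model. We write $\B\preceq_1\A$ if $\B$ is a substructure of $\A$ and existential formulas with parameters in $\B$ have the same truth value in both.

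\begin{theorem}\label{thm:known}
Let $\A$ be finitely generated.
\begin{enumerate}
\item \textup{\cite{HTH18}} $\A$ has a $\dS$ Scott sentence if and only if no proper $\B\preceq_1\A$ is isomorphic to $\A$.
\item \textup{\cite{AKM}} If $\A$ is a computable group, then it has a computable $\dS$ Scott sentence if and only if the orbit of every generating tuple is defined by a computable $\Pi^0_1$ formula.
\item \textup{\cite[Theorem 5.5]{HTH}} $\Th_2(\A)$ fails to be quasi-categorical if and only if there are finitely generated $\A'\preceq_1\B\preceq_1\A$ with $\A'\cong\A$ and $\B\not\cong\A$.
\end{enumerate}
\end{theorem}

\subsection{Effective Interpretations}

A relation on tuples is $\Sigma^\comp_1$ if it is defined without parameters by c.e.\ disjunctions of existential formulas, uniformly in the lengths of the tuples. It is $\Delta^\comp_1$ if its complement is also $\Sigma^\comp_1$. An \emph{effective interpretation} of $\A$ in $\B$ presents a copy of $\A$ as a quotient of a subset of $B^{<\omega}$, where the subset, the equivalence relation, and the relations and graphs of functions are uniformly $\Delta^\comp_1$. As usual, natural numbers may be coded into the lengths of tuples.

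Interpretations in both directions form an \emph{effective bi-interpretation} if, in each of the two structures, the resulting isomorphism from its doubly interpreted copy is $\Delta^\comp_1$. A class is \emph{reducible via effective bi-interpretability} to another if each member of the first is effectively bi-interpretable with a member of the second, always by the same formulas. See \cite{Mon,HTMMM}.

We use two standard facts. Effectively bi-interpretable structures have isomorphic automorphism groups \cite{HTMM}. And if fixed formulas effectively interpret $F(\A)$ in $\A$ for all $\A$ in some class, then for each $\dS$ sentence $\varphi$ there is a $\dS$ sentence $\varphi^F$ such that, on this class, $\A\models\varphi^F$ if and only if $F(\A)\models\varphi$ \cite[Lemma 5.8]{HTH}.

\subsection{Finite Presentations}

A \emph{universal Horn theory} $T$ is a set of sentences $\forall\bar x\,(\alpha_1\wedge\dots\wedge\alpha_r\to\alpha)$, where $r\ge0$ and $\alpha$ and the $\alpha_i$ are atomic. We call $T$ \emph{equational} if $r=0$ in every axiom; relation symbols are still allowed.

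\begin{definition}
A model $\A$ of $T$ is \emph{finitely presented} if there are a non-empty generating tuple $\bar a$ and a finite conjunction $P(\bar x)$ of atomic formulas true of $\bar a$ such that $T\vdash P\to\alpha$ for every atomic formula $\alpha(\bar x)$ true of $\bar a$.
\end{definition}

Every such conjunction presents a model of $T$, and every model is the direct limit of a sequence of finitely presented ones. A retract of a finitely presented model is finitely presented: one adds equations saying that each generator equals its image under the retraction.

\section{Groups Are Universal for Finitely Presented Structures}\label{sec:groups}

Theorem \ref{thm:main} follows from parts (1) and (3) of the next theorem.

\begin{theorem}\label{thm:strong}
Let $T$ be a c.e.\ universal Horn theory. There are a hyperbolic group $K$, with a generating tuple $\bar c$, and a functor $G$ from models of $T$ and their homomorphisms to groups, with the following properties. Each $G(\A)$ has the form $N(\A)\rtimes K$ with $N(\A)$ free, each $G(h)$ is the identity on $K$, and:
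\begin{enumerate}
\item $\A$ and $(G(\A),\bar c)$ are effectively bi-interpretable, by formulas independent of $\A$.
\item The orbit of $\bar c$ in $G(\A)$ is its conjugacy class, and it is defined by a finitary quantifier-free formula independent of $\A$.
\item $\A$ is a finitely presented model of $T$ if and only if $G(\A)$ is a finitely presented group. If $T$ is equational, then $\A$ is finitely generated if and only if $G(\A)$ is.
\item For each homomorphism $G(\A)\to G(\B)$, exactly one of the following holds: it is trivial, it is conjugate to the projection onto $K$, or it is conjugate to $G(h)$ for a unique homomorphism $h\colon\A\to\B$.
\end{enumerate}
\end{theorem}

In particular $\Out(G(\A))\cong\Aut(\A)$, and $G(\A)\cong G(\B)$ if and only if $\A\cong\B$.

The construction has four steps. We first replace $\A$ by a set on which a monoid acts, and then arrange for the monoid to be finitely presented. The central step turns this action into an action of a finitely presented group $\Gamma$ on a free group. Points of the set become the solutions of a finite system of equations, and these equations imply that the image of a solution under the monoid is again a solution. It is therefore enough to impose them on the generators. Finally we replace $\Gamma$, whose word problem and endomorphisms we do not control, by a small cancellation group $K$.

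\subsection{From Structures to Monoid Actions}

This step is a one-sorted form of the familiar representation of models as functors on finite presentations; see \cite{AR}. If $S$ is a monoid with zero, an \emph{$S$-set} is a set with a base point $*$ and a right action of $S$ such that $x0=*$ for all $x$. An \emph{$S$-map} is an equivariant map. The $S$-sets form a variety, so we can speak of their presentations.

A \emph{positive sort} consists of a number $n\ge1$ and a finite conjunction $P(x_1,\dots,x_n)$ of atomic formulas. We write $\top_n$ for the empty conjunction. \emph{If $T$ is equational, the only positive sorts we allow are the $\top_n$.} For each relation symbol $R$ there is also a \emph{negative sort} $\neg R(x_1,\dots,x_n)$.

An \emph{arrow} $\bar t\colon P\to Q$ consists of a positive sort $P$, a sort $Q$, and a tuple of terms in the variables of $P$, one for each variable of $Q$. If $Q$ is positive we require that $T\vdash P\to Q(\bar t)$. The product of $\bar t\colon P\to Q$ and $\bar u\colon Q\to Q'$ is $\bar u(\bar t)\colon P\to Q'$, and all other products of arrows are $0$. Identify $\bar t,\bar u\colon P\to Q$ if $T\vdash P\to\bar t=\bar u$, and identify $\bar t\colon P\to\neg R$ with $0$ if $T\vdash P\to R(\bar t)$. These identifications respect products. After adjoining $1$, we obtain a monoid with zero $S$.

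Since $T$ is c.e., we can effectively list the elements of $S$, with repetitions, as $m_0=1$, $m_1=0$, $m_2,\dots$, and the set
\[ W=\{(i,j,l): m_im_j=m_l\} \]
is c.e.

For $\A\models T$, let $Q(\A)$ be the set of tuples satisfying the sort $Q$, and put
\[ X(\A)=\{*\}\sqcup\bigsqcup_Q Q(\A). \]
An arrow $\bar t\colon P\to Q$ sends $\bar a\in P(\A)$ to $\bar t(\bar a)\in Q(\A)$ if this tuple satisfies $Q$. It sends everything else to $*$. This makes $X(\A)$ an $S$-set. A homomorphism $h\colon\A\to\B$ induces an $S$-map $X(h)$ by acting on coordinates, except that a tuple of sort $\neg R$ goes to $*$ if its image satisfies $R$.

\begin{lemma}\label{lem:X}
Let $\A$ and $\B$ be models of $T$.
\begin{enumerate}
\item An $S$-map $X(\A)\to X(\B)$ is either constant with value $*$, or is $X(h)$ for a unique homomorphism $h$.
\item If $\A$ is finitely presented, then so is $X(\A)$. If $T$ is equational and $\A$ is finitely generated, then so is $X(\A)$.
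\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\eta$ be an $S$-map. For positive $P$, the identity arrow $\id_P$ shows that $\eta$ maps $P(\A)$ into $P(\B)\cup\{*\}$. So if $x\in P(\A)$ and $\bar t$ is an arrow from $P$ to a positive sort, then $\eta(x)=*$ if and only if $\eta(x\bar t)=*$. Any two elements of positive sorts are linked by such arrows: each maps to its underlying tuple in some $\top_n(\A)$, and two tuples are projections of their concatenation. The elements of positive sorts generate $X(\A)$. Hence either $\eta$ is constant, or none of these elements goes to $*$.

In the second case let $h$ be the restriction of $\eta$ to $\top_1(\A)=A$. The arrows $x_i\colon P\to\top_1$ show that $\eta$ acts on $P(\A)$ by applying $h$ to each coordinate. The arrows $f(\bar x)\colon\top_n\to\top_1$ show that $h$ preserves functions and constants. It preserves relations because $R(\bar a)$ holds exactly when $\bar x\colon\top_n\to\neg R$ sends $\bar a$ to $*$. So $\eta=X(h)$.

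(2) Let $P$ present $\A$ on the generators $\bar a=(a_1,\dots,a_n)$. Suppose first that $T$ is not equational, so that $P$ is a sort. Let $Z$ be the $S$-set with one generator $z$ and the relation $z\id_P=z$. Its elements are $*$ and the $z\bar t$, for $\bar t$ an arrow out of $P$. Map $z$ to $\bar a\in P(\A)$. Each atomic formula true of $\bar a$ is provable from $P$. Applied to the conjuncts of $Q(\bar t)$, this shows that $Z\to X(\A)$ is onto. Applied to $\bar t=\bar u$ and to $R(\bar t)$, it shows that the map is injective.

Now suppose that $T$ is equational. Any generating tuple $\bar a\in\top_n(\A)$ generates $X(\A)$. Write $P$ as $\bar u=\bar v\wedge\bigwedge_jR_j(\bar w_j)$. Let $Z$ have one generator $z$ and the relations
\[ z\id_{\top_n}=z,\qquad z\cdot(\bar x,\bar u)=z\cdot(\bar x,\bar v),\qquad z\cdot(\bar w_j\colon\top_n\to\neg R_j)=*. \]
We show that the surjection $Z\to X(\A)$ given by $z\mapsto\bar a$ is injective. Since the axioms have no hypotheses, two terms agree at $\bar a$ exactly when they are connected by equalities provable in $T$ and by steps $r(\bar x,\bar u)\leftrightarrow r(\bar x,\bar v)$, with $r$ a term. Indeed, these steps generate a congruence containing the pairs $(u_i,v_i)$. The second relation of $Z$ allows such a step in any one coordinate of a tuple. So $z\bar t=z\bar t'$ whenever $\bar t,\bar t'\colon\top_n\to Q$ agree at $\bar a$. Also, $R$ holds in $\A$ only of tuples $\bar w(\bar a)$ for which $R(\bar w)$ is an instance of an axiom or a conjunct of $P$. In both cases $z\cdot(\bar w\colon\top_n\to\neg R)=*$.
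\end{proof}

\subsection{A Finitely Presented Monoid}

Next we add registers in which $W$ can be enumerated. The idea is that of the hidden sorts of Bergstra and Tucker \cite{BT}; compare also Murskii's embedding theorem for semigroups \cite{Mur}.

Consider states $(x,n_1,\dots,n_k)$, where each $n_j\in\omega$ and $x$ lies in a set with unary operations $m_0,m_1,\dots$. A \emph{program} is a finite word in the following instructions:
\begin{itemize}
\item $s_j$: add $1$ to register $j$;
\item $r_j$: reset register $j$ to $0$;
\item $\varepsilon$: replace $x$ by $xm_{n_1}$, and then reset register $1$;
\item $L_j[p]$, where $p$ is a program not mentioning register $j$: run $p$ exactly $n_j$ times, and then reset register $j$.
\end{itemize}
Here $\varepsilon$ mentions register $1$, and $L_j[p]$ mentions register $j$ and those mentioned by $p$. The program $r_ar_bL_j[s_as_b]L_b[s_j]$ copies register $j$ to register $a$. Looping on copies in fresh registers, we can therefore simulate the loop programs of \cite{MR} without using $\varepsilon$, and these compute all primitive recursive functions.

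Let $n\mapsto(i(n),j(n),l(n))$ be a primitive recursive enumeration of $W$. We fix two programs $u$ and $v$, and let $k$ be the number of registers they need. Both begin by resetting every register but the second, whose content we call $n$, and both end by resetting every register. In between, $u$ executes $\varepsilon$ twice, with $i(n)$ and then $j(n)$ in register $1$, while $v$ executes $\varepsilon$ once, with $l(n)$ in register $1$.

Let $M$ be the monoid generated by a zero $0$, the $s_j$ and $r_j$ for $j\le k$, the letter $\varepsilon$, and one letter for each loop occurring at any depth in $u$ or $v$. Write $e=r_1\cdots r_k$ and $\hat m_i=s_1^i\varepsilon$. Besides those saying that $0$ is a zero, $M$ has the following finitely many relations:
\begin{enumerate}[label=(M\arabic*)]
\item $s_j$ and $r_j$ commute with every generator not mentioning register $j$;
\item $s_jr_j=r_jr_j=r_j$ and $\varepsilon r_1=\varepsilon$;
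\item $r_jL=r_j$ and $s_jL=pL$ for each generator $L=L_j[p]$;
\item $u=v$, $e\hat m_0=e$, and $e\hat m_1=0$.
\end{enumerate}
For an $S$-set $X$, let $Y(X)$ be $X\times\omega^k$ with $\{*\}\times\omega^k$ collapsed to the base point. Running the instructions satisfies these relations, so $Y(X)$ is an $M$-set. We identify $X$ with $X\times\{\bar0\}$, which is the set of fixed points of $e$ and generates $Y(X)$. An $S$-map $\eta$ induces the $M$-map $Y(\eta)=\eta\times\id$.

\begin{lemma}\label{lem:Y}
Every $M$-map $Y(X)\to Y(X')$ is $Y(\eta)$ for a unique $S$-map $\eta$. If $X$ is finitely generated or finitely presented, then so is $Y(X)$.
\end{lemma}

\begin{proof}
Let $Z$ be any $M$-set, and let $Z_0$ be the set of fixed points of $e$. These are the points fixed by all the $r_j$. By (M1) and (M2), $Z_0$ is closed under the operations $\hat m_i$. Using these as the unary operations, we may run programs on $Z_0\times\omega^k$. Define
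\[ \theta(z,\bar n)=zs_1^{n_1}\cdots s_k^{n_k}\in Z. \]
We claim that $\theta$ commutes with every instruction which is a generator of $M$. For $s_j$, $r_j$, and $\varepsilon$ this follows directly from (M1) and (M2). For $L=L_j[p]$, we may assume by induction that $\theta$ commutes with $p$. Write $\theta(z,\bar n)=z's_j^{n_j}$, where $z'$ is the value of $\theta$ with register $j$ set to $0$. By (M1) and (M3), $z's_j^{n_j}L=z'p^{n_j}L$. Since $z'p^{n_j}$ is fixed by $r_j$, it is fixed by $L$. So $\theta(z,\bar n)L=z'p^{n_j}$, which proves the claim.

Applying $u=v$ to $zs_2^n$ now gives $z\hat m_{i(n)}\hat m_{j(n)}=z\hat m_{l(n)}$ for all $z\in Z_0$. Also $z\hat m_0=z$ and $z\hat m_1=*$. If $m_i=m_l$ then $(i,0,l)\in W$, so $z\hat m_i=z\hat m_l$. Thus $Z_0$ is an $S$-set, and $\theta$ induces an $M$-map $Y(Z_0)\to Z$. It follows that each $S$-map $\eta\colon X\to Z_0$ extends to a unique $M$-map $Y(X)\to Z$, namely $\theta\circ Y(\eta)$, and that every $M$-map arises in this way.

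Taking $Z=Y(X')$ gives the first assertion. The same universal property shows that a presentation of $X$ becomes a presentation of $Y(X)$ if we replace each $m_i$ by $\hat m_i$ and add the relation $ze=z$ for each generator $z$.
\end{proof}

Adding letters for initial segments of the words in the relations, we obtain a finite generating set $\Omega\ni0,1$ of $M$ and a finite set $E$ of relations $fg=f'$, with $f,g,f'\in\Omega$, such that the following holds. An $M$-set is the same thing as a pointed set with operations $f\in\Omega$ satisfying $y1=y$, $y0=*$, and $(yf)g=yf'$ for each relation in $E$. We include $1f=f$ and $f1=f$ in $E$ for all $f\in\Omega$.

\subsection{Acting on a Free Group}

Let $I=\{1,\dots,17\}$. Let $\Gamma$ be the finitely presented group generated by the alternating group $\Alt(I)$ and letters $t^f_{ij}$, for $f\in\Omega$ and distinct $i,j\in I$, subject to:
\begin{enumerate}[label=(R\arabic*)]
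\item $\sigma t^f_{ij}\sigma^{-1}=t^f_{\sigma i,\sigma j}$ for $\sigma\in\Alt(I)$;
\item $t^f_{ij}$ commutes with $t^g_{kl}$ if $i\notin\{k,l\}$ and $k\ne j$;
\item $t^g_{jk}t^f_{ij}=t^f_{ij}t^{f'}_{ik}t^g_{jk}$ if $i,j,k$ are distinct and $fg=f'$ is in $E$;
\item $t^0_{ij}=1$.
\end{enumerate}
These are modeled on the Steinberg relations and their analogues for Nielsen automorphisms \cite{Ger}; compare the finite presentations of Steinberg groups in \cite{KM}.

A \emph{$\Gamma$-group} is a group with a left action of $\Gamma$ by automorphisms. For an $M$-set $Y$, let $N(Y)$ be the free group on the letters $y_i$, for $y\in Y\setminus\{*\}$ and $i\in I$. Put $*_i=1$. Define automorphisms of $N(Y)$ by
\[ \sigma(y_i)=y_{\sigma i},\qquad t^f_{ij}(y_i)=y_i\,(yf)_j,\qquad t^f_{ij}(y_k)=y_k\quad(k\ne i). \]
Relations (R1), (R2), and (R4) are clear. Both sides of (R3) send $y_i$ to $y_i(yf)_j(yf')_k$, send $y_j$ to $y_j(yg)_k$, and fix the other letters. So $N$ is a functor from $M$-sets to $\Gamma$-groups.

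\begin{definition}
A \emph{frame} in a $\Gamma$-group $H$ is a tuple $\xi=(\xi_i)_{i\in I}$ from $H$ such that:
\begin{enumerate}[label=(F\arabic*)]
\item $\sigma(\xi_i)=\xi_{\sigma i}$ for $\sigma\in\Alt(I)$;
\item $t^g_{kl}(\xi_i)=\xi_i$ for $k\ne i$;
\item $t^1_{ij}(\xi_i)=\xi_i\xi_j$.
\end{enumerate}
Let $\Fr(H)$ be the set of frames, with base point $(1,\dots,1)$.
\end{definition}

\begin{lemma}\label{lem:frames}
If $\xi$ is a frame and $f\in\Omega$, then $(\xi f)_j:=\xi_i^{-1}t^f_{ij}(\xi_i)$ does not depend on the choice of $i\ne j$, and $\xi f$ is a frame. These operations make $\Fr(H)$ an $M$-set.
\end{lemma}

\begin{proof}
Put $d_{ij}=\xi_i^{-1}t^f_{ij}(\xi_i)$. By (R2) and (F2),
\begin{equation}\label{eq:fix}
t^g_{kl}(d_{ij})=d_{ij}\quad\text{if } i\notin\{k,l\}\text{ and }k\ne j.
\end{equation}
Let $i,j,k$ be distinct. Since $1f=f$ is in $E$, we have $t^f_{kj}t^1_{ik}=t^1_{ik}t^f_{ij}t^f_{kj}$. Applying both sides to $\xi_i$ gives $\xi_i\xi_kd_{kj}=\xi_i\xi_k\,t^1_{ik}(d_{ij})$, so $t^1_{ik}(d_{ij})=d_{kj}$. Choose a fourth index $l$. Using this equation for $l,j,k$, together with (R2) and \eqref{eq:fix}, we get
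\[ t^1_{ik}(d_{kj})=t^1_{ik}t^1_{lk}(d_{lj})=t^1_{lk}t^1_{ik}(d_{lj})=t^1_{lk}(d_{lj})=d_{kj}. \]
As $t^1_{ik}$ is injective, $d_{ij}=d_{kj}$. So $\xi f$ is well defined.

It satisfies (F1) by (R1). It satisfies (F2) by \eqref{eq:fix}, since we may choose $i\notin\{j,k,l\}$. Now let $fg=f'$ be in $E$. Apply (R3) to $\xi_i$, use (F2) for $\xi$ and $\xi f'$, and cancel $\xi_i$. The result is
\[ t^g_{jk}\bigl((\xi f)_j\bigr)=(\xi f)_j\,(\xi f')_k. \]
For the relation $f1=f$ this is (F3), so $\xi f$ is a frame. For a general relation it says that $(\xi f)g=\xi f'$. Finally $\xi1=\xi$ by (F3), and $\xi0$ is the base point by (R4).
\end{proof}

The next lemma recovers $Y$ from $N(Y)$. Its first part is the observation, going back to Kan \cite{Kan}, that a comultiplication on a free group determines a basis.

\begin{lemma}\label{lem:N}
Let $Y$ and $Y'$ be $M$-sets.
\begin{enumerate}
\item The map $y\mapsto(y_i)_{i\in I}$ is an isomorphism from $Y$ to $\Fr(N(Y))$.
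\item Every $\Gamma$-homomorphism $N(Y)\to N(Y')$ is induced by a unique $M$-map $Y\to Y'$.
\item If $Y$ is finitely generated or finitely presented, then so is $N(Y)$ as a $\Gamma$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map is clearly an injective $M$-map. Let $\xi$ be a frame. Permutations act on reduced words letter by letter, and $\xi_1$ is fixed by the stabilizer of $1$. So all letters of $\xi_1$ have index $1$, and $\xi_i$ is the same word with index $i$. By (F3), substituting $y_1y_2$ for each $y_1$ in $\xi_1$ gives $\xi_1\xi_2$. Both of these words are reduced. If $\xi_1\neq1$, the first two letters of the former have different indices, so $\xi_1$ has length one. It is not $y_1^{-1}$, because $y_2^{-1}y_1^{-1}\ne y_1^{-1}y_2^{-1}$.

(2) For any $\Gamma$-group $H$, the rule $\psi(y_i)=\eta(y)_i$ is a bijection between $\Gamma$-homomorphisms $\psi\colon N(Y)\to H$ and $M$-maps $\eta\colon Y\to\Fr(H)$. Indeed, equivariance of $\psi$ on the letters says exactly that each $\eta(y)$ is a frame and that $\eta(yf)=\eta(y)f$. Take $H=N(Y')$ and use (1).

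(3) Take a presentation of $Y$. By Lemma \ref{lem:frames}, an $M$-map $Y\to\Fr(H)$ amounts to a choice of one frame for each generator, such that these frames satisfy the relations of $Y$. Being a frame is a finite system of equations in the language of $\Gamma$-groups, and each relation of $Y$ becomes $17$ further equations. By the bijection in (2), the $\Gamma$-group presented by these equations has the same universal property as $N(Y)$.
\end{proof}

\begin{lemma}\label{lem:Gamma}
\leavevmode
\begin{enumerate}
\item $\Gamma$ is generated by its elements of order $17$, and also by its elements of order $3$.
\item Every homomorphic section of $N(Y)\rtimes\Gamma\to\Gamma$ is conjugate to the inclusion by an element of $N(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the quotient of $\Gamma$ by the normal closure of a $17$-cycle or of a $3$-cycle. The simple group $\Alt(I)$ is killed. By (R1), $t^f_{ij}$ becomes an element $t^f$ independent of $i,j$, and by (R2) these elements commute. By (R3), $t^ft^1=t^1t^ft^f$, so $t^f=1$. The quotient is trivial.

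(2) Write the section as $\gamma\mapsto z(\gamma)\gamma$. The group $N(Y)\rtimes\Alt(I)$ acts without inversions on the Cayley tree of $N(Y)$, and the vertex stabilizers are the $N(Y)$-conjugates of $\Alt(I)$. A finite subgroup fixes a vertex. So after conjugating, $z$ is trivial on $\Alt(I)$, and then $z(\sigma\gamma\sigma^{-1})=\sigma(z(\gamma))$.

Let $a=z(t^f_{12})$ and $b=z(t^f_{34})$. Every even permutation fixing $1$ and $2$ fixes $a$, so the letters of $a$ have indices $1$ and $2$. The word $b$ is the image of $a$ under $(1\,3)(2\,4)$. Hence $t^f_{12}$ fixes $b$ and $t^f_{34}$ fixes $a$, and (R2) gives $ab=ba$. These words use disjoint sets of letters and have the same length, so $a=b=1$. By (R1), $z$ is trivial on all the generators of $\Gamma$.
\end{proof}

\subsection{Small Cancellation}

We use the following facts about a finite $C'(1/8)$ presentation; see \cite[Chapter V, Theorems 4.4 and 10.1]{LS}. By \emph{Greendlinger's lemma}, a non-empty freely reduced word representing $1$ has a subword which is more than $5/8$ of a cyclic permutation of a relator or its inverse. Consequently Dehn's algorithm solves the word problem, and the group is hyperbolic. By the \emph{torsion theorem}, a non-trivial element of finite order is conjugate to a power of a word $w$ such that some $w^n$, $n>1$, is a relator.

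The next lemma is a version of the Rips construction \cite{Rips}. We obtain rigidity from generators of finite order, as in \cite{MS} and \cite[Lemma 3.8]{HTH}.

\begin{lemma}\label{lem:K}
There are a group $K=\la c_1,\dots,c_m\ra$ with a finite $C'(1/8)$ presentation and a surjection $q\colon K\to\Gamma$ such that:
\begin{enumerate}
\item each $c_i$ has order $17$, and $\ker q$ is the subgroup generated by $c_1$ and $c_2$;
\item only the identity commutes with both $c_1$ and $c_2$;
\item every endomorphism of $K$ is trivial or an inner automorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Gamma}, $\Gamma$ has a finite generating set $\gamma_3,\dots,\gamma_m$ of elements of order $17$ which is closed under inverses; write $\gamma_{i'}=\gamma_i^{-1}$. On these generators $\Gamma$ has a finite presentation whose relators are positive words. Let $\mathcal R$ consist of the words
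\[ c_ic_{i'},\qquad c_ic_1c_{i'},\qquad c_ic_2c_{i'}\qquad(i\ge3), \]
together with $c_{i_1}c_1c_{i_2}c_1\cdots c_1c_{i_s}$ for each relator $\gamma_{i_1}\cdots\gamma_{i_s}$. Put
\[ B_r(x,y)=(xy)^ry,\qquad v_n(x,y)=B_n(x,y)B_{n+1}(x,y)\cdots B_{n+102}(x,y). \]
The relators of $K$ are the $c_i^{17}$ and the following \emph{long relators}:
\[ v_{n(i,j)}(c_i,c_j)\quad(i\in\{1,2\},\ j\ne i),\qquad\qquad \rho\,v_{n(\rho)}(c_1,c_2)\quad(\rho\in\mathcal R). \]
We choose the numbers $n=n(i,j),n(\rho)$ congruent to $-1$ modulo $17$, with the intervals $[n,n+102]$ pairwise disjoint and contained in $[D,2D]$. Here $D\ge100$ is sufficiently large, and exceeds the length of every $\rho$. For such $n$, the exponent sums of $x$ and $y$ in $v_n$ are $-1$ and $0$ modulo $17$. Thus
\begin{equation}\label{eq:commute}
v_n(x,y)=x^{-1}\quad\text{whenever $x$ and $y$ commute and $x^{17}=y^{17}=1$.}
\end{equation}

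\emph{The small cancellation condition.} Each long relator is positive and has length greater than $206D$. Read cyclically, it contains no cube of a letter, and it contains the square of a letter exactly at the end of each block $B_r$. Cut it after each square. The resulting \emph{segments} are the blocks, except that $\rho$ is attached to the first block. They have length at most $6D$, and no segment occurs twice among all the long relators. A subword of length $13D$ contains a whole segment and the square before it, and so it determines its relator and its position. Hence pieces of long relators have length less than $13D<206D/8$, and no long relator is a proper power. Pieces of $c_i^{17}$ have length at most $2<17/8$. So the presentation is $C'(1/8)$.

Write $C_i=\la c_i\ra$. By Greendlinger's lemma, a product of powers of at most three distinct generators, with exponents in $[-8,8]$, is trivial only if all the exponents are zero. In particular $c_i$ has order $17$ and $C_1\cap C_2=1$. By the torsion theorem, every element of finite order is conjugate into some $C_i$.

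\emph{Proof of (1).} By \eqref{eq:commute}, sending $c_1,c_2$ to $1$ and $c_i$ to $\gamma_i$ defines a surjection $q$. Let $K_0=\la c_1,c_2\ra$. Every word of $\mathcal R$ lies in $K_0$, so $c_ic_jc_i^{-1}=(c_ic_jc_{i'})(c_ic_{i'})^{-1}\in K_0$ for $i\ge3$ and $j\le2$. As $c_i$ has finite order, $K_0$ is normal. The relators of $\Gamma$ hold in $K/K_0$, so $K_0=\ker q$.

\emph{Claim 1. If $z\notin C_kC_l$, then $C_k$ and $zC_lz^{-1}$ generate their free product.}

We may take $z$ to be a shortest word representing an element of its double coset $C_kzC_l$. Then $z$ is non-empty, does not begin with $c_k^{\pm1}$, does not end with $c_l^{\pm1}$, and does not contain more than half of a relator. If the claim fails, some word
\[ c_k^{a_1}zc_l^{b_1}z^{-1}\cdots c_k^{a_s}zc_l^{b_s}z^{-1},\qquad s\ge1,\quad 0<|a_i|,|b_i|\le8, \]
represents $1$. This word is freely reduced; let $w$ be the subword given by Greendlinger's lemma. All letters of $w$ have the same sign, whereas each displayed power after the first lies between two mutually inverse letters. So $w$ lies within one copy of $z^{\pm1}$ and the powers next to it. If $w$ comes from a long relator, deleting at most $16$ letters leaves more than half of that relator inside $z^{\pm1}$. If it comes from $c_i^{17}$, it is a power of one letter, of length at least $11$, and so it lies entirely inside $z^{\pm1}$. Both are contradictions.

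\emph{Proof of (2).} By Claim 1 with $k=l$, the centralizer of $c_k$ is $C_k$. Now use $C_1\cap C_2=1$.

\emph{Claim 2. If $x,y\in K$ satisfy $x^{17}=y^{17}=v_{n(i,j)}(x,y)=1$ and $x\ne1$, then the pair $(x,y)$ is conjugate to $(c_i,c_j)$.}

Write $n=n(i,j)$. By \eqref{eq:commute}, $x$ and $y$ do not commute. After conjugating, $x=c_k^a$ and $y=zc_l^bz^{-1}$, with $a,b$ non-zero modulo $17$. If $z\notin C_kC_l$, then $v_n(x,y)\ne1$ by Claim 1. So after a further conjugation $y=c_l^b$, and $k\ne l$.

Let $w$ be the word $v_n(c_k^a,c_l^b)$, with the exponent of each maximal power reduced into $[-8,8]$. All exponents of $c_k$ in $w$ are equal. Modulo $17$, the exponents of $c_l$ are, for $r=n,\dots,n+102$ in turn, a run of $r-1$ copies of $b$ followed by a single $2b$. By Greendlinger's lemma, $w$ or $w^{-1}$ contains more than $128D$ consecutive letters of a cyclic long relator. These include four consecutive blocks $B_{r-1}B_rB_{r+1}B_{r+2}$ in some pair of letters $(x',y')$. So $w$ or $w^{-1}$ has consecutive maximal powers of $y'$ with exponents
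\[ 2,\ \underbrace{1,\dots,1}_{r-1},\ 2,\ \underbrace{1,\dots,1}_{r},\ 2, \]
separated by single letters $x'$. These exponents vary, so $y'=c_l$ and $x'=c_k$. The lengths of the runs increase, so they occur in $w$ and not in $w^{-1}$. Hence $a\equiv b\equiv1$ and $r\in[n,n+102]$. As the intervals are disjoint, the long relator is $v_n(c_i,c_j)$, and $(k,l)=(i,j)$.

\emph{Proof of (3).} Let $\psi$ be an endomorphism. If $\psi(c_1)=1$, then the relator $v_{n(2,1)}(c_2,c_1)$ and \eqref{eq:commute} give $\psi(c_2)=1$. So $\psi$ factors through $\Gamma$. It is then trivial, because $\Gamma$ is generated by elements of order $3$ and $K$ has none.

Otherwise, by Claim 2, we may conjugate so that $\psi$ fixes $c_1$ and $c_2$. Let $j\ge3$. By Claim 2 and the description of centralizers, $\psi(c_j)=c_1^ac_jc_1^{-a}=c_2^bc_jc_2^{-b}$ for some $a,b$. Then $c_2^{-b}c_1^a\in C_j$, which forces $c_1^a=1$. So $\psi$ fixes $c_j$.
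\end{proof}

\subsection{The Group $G(\A)$}

Put $N(\A)=N(Y(X(\A)))$, let $K$ act on it through $q$, and define
\[ G(\A)=N(\A)\rtimes K. \]
Each step is a functor, so $G$ is one. Let $\pi\colon G(\A)\to K$ be the projection, and let $K_0=\ker q$. By Lemma \ref{lem:K}, $N(\A)$ is the centralizer of $\{c_1,c_2\}$ in $G(\A)$. No non-trivial element of $N(\A)$ is fixed by $\Alt(I)$, so the centralizer of $K$ is trivial. If $\B$ is a substructure of $\A$, then $G(\B)$ is a subgroup of $G(\A)$, and it is proper if $\B$ is.

\begin{lemma}\label{lem:rigid}
Every non-trivial homomorphism $\psi\colon K\to G(\A)$ is conjugate to the inclusion.
\end{lemma}

\begin{proof}
Since $K$ is generated by torsion and $N(\A)$ is torsion-free, $\pi\psi$ is non-trivial. By Lemma \ref{lem:K} we may assume that it is the identity. For $i=1,2$ write $\psi(c_i)=w_ic_i$ with $w_i\in N(\A)$. The two factors commute, so $w_i^{17}=1$ and $w_i=1$. Thus $\psi$ is the identity on $K_0$, and it induces a section of $G(\A)/K_0=N(\A)\rtimes\Gamma\to\Gamma$. By Lemma \ref{lem:Gamma}, after conjugating by an element of $N(\A)$ we have $\psi(g)\in gK_0$ for all $g\in K$. Since $\pi\psi(g)=g$, we get $\psi(g)=g$.
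\end{proof}

\begin{lemma}\label{lem:biint}
$\A$ and $(G(\A),\bar c)$ are effectively bi-interpretable, uniformly in $\A$.
\end{lemma}

\begin{proof}
We first interpret the group in $\A$. An element of $G(\A)$ is named by a word in $\bar c$ and the letters $(x,\bar n)_i$, and such a name is coded by a natural number and a tuple from $\A$. A generator of $M$ sends $(x,\bar n)$ to $(xm_{i_1}\cdots m_{i_s},\bar n')$, where $i_1,\dots,i_s$ and $\bar n'$ are computed from $\bar n$ alone. So, consulting finitely many atomic facts about the tuple, we can check that a name is legitimate, move the letters $\bar c$ to the right, and freely reduce what is left. The word problem of $K$ is solvable. Hence the set of names, equality, and multiplication are $\Delta^\comp_1$.

For the other direction, fix words in $\bar c$ lifting the generators of $\Gamma$. The frames of $N(\A)$ are the $17$-tuples from $G(\A)$ which commute with $c_1,c_2$ and satisfy (F1)--(F3). This is a finite system of equations over $\bar c$. By Lemma \ref{lem:N} we may identify these frames with the points of $Y(X(\A))$, and then each element of $M$ acts by group words over $\bar c$. For a positive sort $P$, with $\id_P=m_i$, the set $P(\A)$ consists of the frames satisfying
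\[ \xi\ne*,\qquad \xi e=\xi,\qquad \xi\hat m_i=\xi. \]
This is a quantifier-free formula, computable from $P$. The coordinates of $\xi\in P(\A)$ are found by applying the arrows $x_j\colon P\to\top_1$. We take $\top_1(\A)$ as the domain of the interpretation. Given a tuple $\bar a$ from this domain, there is a unique frame in $\top_n(\A)$ with coordinates $\bar a$. Applying an arrow to it evaluates a function symbol at $\bar a$, and applying $\bar x\colon\top_n\to\neg R$ decides $R(\bar a)$. So the graphs of the functions, the relations, and their complements are uniformly existentially definable.

It remains to consider the two compositions. In $\A$, the element $a$ corresponds to the frame $((a,\bar0)_i)_{i\in I}$, and it is $\Delta^\comp_1$ to say that $17$ names denote this frame. In $G(\A)$, we must evaluate a name written over the interpreted copy of $\A$. To evaluate a letter $(x,\bar n)_i$, find the unique frame with the sort and coordinates of $x$; for a negative sort, find it in $\top_n(\A)$ and apply the arrow to $\neg R$. Then apply $s_1^{n_1}\cdots s_k^{n_k}$ and take the $i$th entry. Thus evaluation is a $\Sigma^\comp_1$ function with $\Delta^\comp_1$ domain, and so it is $\Delta^\comp_1$. None of these formulas depends on $\A$.
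\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Part (1) is Lemma \ref{lem:biint}. For (2), take the formula saying that $\bar x$ satisfies the relators of $K$ and $x_1\ne1$, and apply Lemma \ref{lem:rigid}.

For (4), let $\psi\colon G(\A)\to G(\B)$. Since $y_j=y_i^{-1}t^1_{ij}(y_i)$, the normal closure of $K$ is all of $G(\A)$. So if $\psi$ is non-trivial, then it is non-trivial on $K$, and after conjugation it is the identity on $K$. This conjugate is unique, because $K$ has trivial centralizer. It maps the centralizer $N(\A)$ of $\{c_1,c_2\}$ into $N(\B)$ by a $\Gamma$-homomorphism. By Lemmas \ref{lem:N} and \ref{lem:Y}, this comes from a unique $S$-map $X(\A)\to X(\B)$. By Lemma \ref{lem:X}, that map is either constant, which gives $\pi$, or is $X(h)$ for a unique $h$, which gives $G(h)$.

For (3), suppose that $\A$ is finitely presented. By Lemmas \ref{lem:X}, \ref{lem:Y}, and \ref{lem:N}, the $\Gamma$-group $N(\A)$ has a finite presentation, say on generators $g_1,\dots,g_s$. As $K_0=\la c_1,c_2\ra$ is normal in $K$, the finitely presented group
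\[ \la K,g_1,\dots,g_s\mid [c_1,g_i]=[c_2,g_i]=1\ \ (i\le s)\ra \]
is $F\rtimes K$, where $F$ is the free $\Gamma$-group on the $g_i$. Adding the relations of $N(\A)$, with the action of $\Gamma$ written as conjugation by words in $\bar c$, gives a finite presentation of $G(\A)$. The same lemmas show that $G(\A)$ is finitely generated if $\A$ is and $T$ is equational.

Conversely, if $G(\A)$ is finitely generated, then its generators lie in $G(\B)$ for a finitely generated substructure $\B$, and so $\B=\A$. Suppose that $G(\A)$ is finitely presented. Write $\A$ as a direct limit of finitely presented models $\A_s$, with maps $p_s\colon\A_s\to\A$. An atomic formula true in the limit is true at a finite stage, so $X$ preserves direct limits. So do $Y$, $N$, and $G$. Hence there are $s$ and $\psi\colon G(\A)\to G(\A_s)$ with $G(p_s)\psi=\id$. As $\psi$ is injective, (4) shows that it is conjugate to some $G(h)$, and then that $p_sh=\id$. So $\A$ is a retract of $\A_s$ and is finitely presented.
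\end{proof}

\section{Structures That Can and Cannot Be Coded}\label{sec:limits}

A finitely presented group with constants is itself a finitely presented model of the group axioms in the expanded language. So Theorem \ref{thm:main} has a converse.

\begin{corollary}
A structure is effectively bi-interpretable with a finitely presented group with finitely many constants if and only if it is effectively bi-interpretable with a finitely presented model of some c.e.\ universal Horn theory.
\end{corollary}

The theory need not be given in advance. Suppose that the set of atomic formulas true of a generating tuple of $\A$ is c.e., and that it has the same solutions in $\A$ as some finite subset $P$. Then $\A$ is a finitely presented model of the sentences $\forall\bar x\,(P\to\alpha)$, for $\alpha$ in this set. This applies to any finitely generated linear group, since its word problem is solvable and Hilbert's basis theorem supplies $P$.

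Call a group or monoid \emph{recursively presented} if it has a presentation with countably many generators and a c.e.\ set of relations.

\begin{lemma}\label{lem:aut}
If $H$ is a finitely presented group and $\bar d\in H$, then $\Aut(H,\bar d)$ and $\Out(H)$ are recursively presented.
\end{lemma}

\begin{proof}
We can enumerate the pairs of tuples of words which define mutually inverse endomorphisms of $H$, and those among them which fix $\bar d$. Use these as generators. The true relations of the form $\alpha\beta=\gamma$ can be enumerated, both in $\Aut(H)$ and in $\Out(H)$.
\end{proof}

Bumagin and Wise \cite{BW} showed that every countable group is the outer automorphism group of a finitely generated group. For finitely presented groups, Lemma \ref{lem:aut} is the only restriction.

\begin{corollary}\label{cor:monoid}
For each recursively presented monoid $Q$ there is a finitely presented group whose conjugacy classes of endomorphisms, with two classes removed, form a monoid isomorphic to $Q$. A group is the outer automorphism group of a finitely presented group if and only if it is recursively presented.
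\end{corollary}

\begin{proof}
Let $\A_Q$ be the set $Q$ with the operations of right multiplication by its generators. The relations of $Q$ give a c.e.\ equational theory, and $\A_Q$ is its free model on one generator. The endomorphisms of $\A_Q$ are the left multiplications. Apply Theorem \ref{thm:strong} and Lemma \ref{lem:aut}.
\end{proof}

Higman's theorem might suggest that every computable finitely generated structure can be coded. This is not so.

\begin{proposition}
There is a computable finitely generated structure which is not effectively bi-interpretable with any finitely presented group with finitely many constants.
\end{proposition}

\begin{proof}
Let $U$ be a non-computable c.e.\ set of primes, enumerated in finite stages $U_s$. Let $H_s\le\mathbb Q$ be generated by $1$ and the $1/p$ for primes $p\notin U_s$. Let $\A$ have domain $\mathbb Q$, a function $x\mapsto x+r$ for each $r\in\mathbb Q$, and a unary relation for each $H_s$. It is computable and generated by $0$. Its automorphisms are the translations by elements of $H=\bigcap_sH_s$. In a recursively presented group, the set of primes $p$ for which a given element has a $p$th root is c.e. For $1\in H$ this set is the complement of $U$. So $\Aut(\A)$ is not recursively presented, and Lemma \ref{lem:aut} applies.
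\end{proof}

\section{Scott Sentences and Quasi Scott Sentences}\label{sec:scott}

\subsection{General Results}

Fix a structure $\A$ generated by a tuple $\bar a$, and let $\kappa(\bar x)$ be the conjunction of the finitary universal formulas true of $\bar a$. In any structure $\B$, a tuple satisfying $\kappa$ generates a copy $\A'$ of $\A$ with $\A'\preceq_1\B$. Call a tuple \emph{anchored} if it begins with a tuple satisfying $\kappa$. Write $\bar b\sim\bar d$ if $\bar b$ and $\bar d$ satisfy the same atomic formulas.

\begin{definition}
A non-empty set $Z$ of anchored $n$-tuples from $\A$ is \emph{elusive} if the following holds. For each finitary existential formula $\varphi$ true in $\A$ of some member of $Z$, and each generating $n$-tuple $\bar g$ of $\A$, there is $\bar b\in Z$ with $\la\bar b\ra\models\varphi(\bar b)$ and $\bar b\not\sim\bar g$.
\end{definition}

\begin{theorem}\label{thm:quasi}
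A finitely generated structure has a $\dS$ quasi Scott sentence if and only if it has no elusive set.
\end{theorem}

\begin{proof}
Let $Z$ be elusive. Suppose that $\A\models\sigma\wedge\tau$, where $\sigma$ is $\Sigma^0_2$ and $\tau=\bigwedge_i\forall\bar y\,\tau_i(\bar y)$ with each $\tau_i$ a $\Sigma^0_1$ formula. We build successively stronger quantifier-free formulas $\chi_s(\bar z)$, each true of some $\bar b_s\in Z$, so as to meet the following countably many requirements.
\begin{itemize}
\item Each atomic formula in $\bar z$ is decided. For this, add whichever of it and its negation is true of $\bar b_s$.
\item For each $i$ and each tuple of terms $\bar t(\bar z)$, some $\chi_s$ implies $\psi(\bar t(\bar z),\bar u(\bar z))$, where $\exists\bar w\,\psi(\bar y,\bar w)$ is a disjunct of $\tau_i$ and $\bar u$ is a tuple of terms. For this, choose a disjunct true of $\bar t(\bar b_s)$, and apply elusiveness to $\chi_s\wedge\exists\bar w\,\psi(\bar t(\bar z),\bar w)$, with any $\bar g$. The witnesses are terms in the new tuple.
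\item Each generating $n$-tuple $\bar g$ of $\A$ fails some $\chi_s$. For this, apply elusiveness to $\chi_s$ and $\bar g$, and add a literal true of the new tuple but not of $\bar g$.
\end{itemize}
The $\chi_s$ determine a consistent complete quantifier-free type, and hence a structure $\B=\la\bar b\ra$. By construction $\B\models\tau$ and $\B\not\cong\A$. Each instance, at terms in $\bar z$, of a conjunct of $\kappa$ holds of every $\bar b_s$, and therefore of $\bar b$. So $\bar b$ is anchored, and $\A'\preceq_1\B$ for a copy $\A'$ of $\A$. It follows that $\B\models\sigma$. Thus $\sigma\wedge\tau$ is not a quasi Scott sentence.

Now suppose that there is no elusive set. Fix $n\ge|\bar a|$. We define existential formulas $\varphi_\alpha$ and generating $n$-tuples $\bar g_\alpha$ by recursion. Let $Z_\alpha$ be the set of anchored $n$-tuples from $\A$ which satisfy no $\varphi_\beta$ with $\beta<\alpha$. If $Z_\alpha$ is non-empty, choose $\varphi_\alpha$ and $\bar g_\alpha$ witnessing that it is not elusive. Then $Z_{\alpha+1}\subsetneq Z_\alpha$, so $Z_\delta$ is empty for some countable $\delta$. Let $\tau_n$ be the conjunction of the sentence $\forall\bar z\,(\kappa\to\bigvee_{\alpha<\delta}\varphi_\alpha)$ and all the sentences
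\[ \forall\bar z\,\Bigl(\kappa\wedge\chi\ \to\ \lambda\vee\bigvee_{\beta<\alpha}\varphi_\beta\Bigr). \]
Here $\kappa$ is applied to the initial segment of $\bar z$, $\alpha<\delta$, the formula $\chi$ is obtained from $\varphi_\alpha$ by substituting terms in $\bar z$ for the quantified variables, and $\lambda$ is a literal true of $\bar g_\alpha$. Since $\neg\kappa$ is $\Sigma^0_1$, the sentence $\tau_n$ is $\Pi^0_2$. It holds in $\A$ by the choice of $\varphi_\alpha$ and $\bar g_\alpha$.

Let $\B$ be a finitely generated model of $\exists\bar x\,\kappa\wedge\bigwedge_n\tau_n$. It has an anchored generating tuple $\bar b$, of some length $n$. Take the least $\alpha$ with $\B\models\varphi_\alpha(\bar b)$. The witnesses are terms in $\bar b$, so $\tau_n$ gives $\bar b\sim\bar g_\alpha$. Hence $\B\cong\A$.
\end{proof}

\subsection{Passing to Groups}

\begin{proposition}\label{prop:transfer}
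Let $T$ be a c.e.\ equational theory, and let $\A$ be a finitely generated model of $T$.
\begin{enumerate}
\item If $G(\A)$ has a $\dS$ quasi Scott sentence, then so does $\A$.
\item Every finitely generated $H\preceq_1G(\A)$ is conjugate to $G(\B)$ for a finitely generated substructure $\B$ of $\A$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\varphi$ be such a sentence. If $\B$ is a finitely generated model of $\bigwedge T\wedge\varphi^G$, then $G(\B)$ is a finitely generated model of $\varphi$. So $G(\B)\cong G(\A)$, and $\B\cong\A$.

(2) By Theorem \ref{thm:strong}(2), $H$ contains a conjugate of $\bar c$, so we may assume that $K\le H$. Let $B$ be the set of elements of $A$ whose frames lie in $H$. We use the formulas from the proof of Lemma \ref{lem:biint}. As $H\preceq_1G(\A)$, the set $B$ is non-empty, and $H$ contains each frame of positive sort whose coordinates are in $B$. So $B$ is the domain of a substructure $\B$, and $G(\B)\le H$.

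Each $g\in H$ is a word in $\bar c$ and the entries of finitely many frames of positive sorts. For a fixed word and fixed sorts, this is an existential statement about $g$ and $\bar c$. So the frames may be chosen in $H$, and then their coordinates lie in $B$. Thus $H=G(\B)$, and $\B$ is finitely generated by Theorem \ref{thm:strong}(3).
\end{proof}

\subsection{Examples}

A \emph{J\'onsson--Tarski algebra} \cite{JT} has a binary operation $[x,y]$ and two unary operations, written $x0$ and $x1$, satisfying
\[ [x,y]0=x,\qquad [x,y]1=y,\qquad [x0,x1]=x. \]
Let $\J(V)$ be the free algebra on a finite non-empty set $V$, and let $\J$ be the free algebra on one generator. We recall the normal form from \cite[Section 2]{Hig74}. The elements $xw$, for $x\in V$ and $w\in2^{<\omega}$, are pairwise distinct. For each element $a$ and all large $\ell$, every $au$ with $|u|=\ell$ has this form, and $a$ is recovered from these by pairing. In particular $\J$ is computable.

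Replacing a basis element $x$ by $x0$ and $x1$ gives another basis, so every $\J(V)$ is isomorphic to $\J$. A finitely generated subalgebra is generated by finitely many elements $xw$, none extending another, and these form part of a basis obtained by repeated splitting. So \emph{every finitely generated subalgebra of $\J$ is isomorphic to $\J$}.

For $x\in V$ and $y\notin V$, let $\rho_k\colon\J(V\cup\{y\})\to\J(V)$ be the retraction with $\rho_k(y)=x0^k$. Any two distinct elements have distinct images for all large $k$. Indeed, by the normal form we need only check this for elements $x'w$ and $yw'$, with $x'\in V$, and there $k>|w|$ suffices. Applying $\rho_k$ to witnesses, we see that $\J(V)\preceq_1\J(V\cup\{y\})$.

\begin{theorem}\label{thm:JT}
$\J$ has no $\dS$ quasi Scott sentence.
\end{theorem}

\begin{proof}
We apply Theorem \ref{thm:quasi}, with $\bar a$ a free generator. Let $Z$ be the set of pairs $(b,d)$ for which $\J$ has a two-element basis $\{b,b'\}$ with $\la d\ra=\la b'\ra$. This set is non-empty. Its members generate $\J$, and they are anchored because $\J(\{b\})\preceq_1\J(\{b,b'\})$.

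Let $\varphi$ be an existential formula true of $(b,d)\in Z$. Define an endomorphism $\eta_k$ of $\J$ on the basis $\{b,b'0,b'1\}$ by
\[ b\mapsto b,\qquad b'0\mapsto b',\qquad b'1\mapsto b'0^k. \]
It maps $\la b'\ra$ onto itself, so $(b,\eta_k(d))\in Z$. It is a retraction $\rho_k$ followed by an isomorphism, so for all large $k$ this pair satisfies $\varphi$ in $\J=\la b,\eta_k(d)\ra$. Finally, $\eta_k$ identifies $b'1$ with $b'0^{j+1}$ only for $j=k$. Since $(b,d)$ generates $\J$, the pairs $(b,\eta_k(d))$ have distinct atomic types. At most one of them has the type of a given $\bar g$, so $Z$ is elusive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(1) Let $T$ be the theory of J\'onsson--Tarski algebras, and let $G_1=G(\J)$. By Theorem \ref{thm:strong}, $G_1$ is finitely presented and computable, so its word problem is solvable. By Theorem \ref{thm:JT} and Proposition \ref{prop:transfer}(1), it has no $\dS$ quasi Scott sentence, and hence no $\dS$ Scott sentence. By Proposition \ref{prop:transfer}(2), every finitely generated $H\preceq_1G_1$ is isomorphic to $G_1$. So $\Th_2(G_1)$ is quasi-categorical by Theorem \ref{thm:known}(3). Finally, $G(\J(\{x\}))$ is a proper retract of $G(\J(\{x,y\}))$, and both are isomorphic to $G_1$.

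(2) Let $U$ be a non-computable c.e.\ set of primes. Let $Q$ be the multiplicative monoid of rationals generated by the positive integers and the $1/p$ for $p\in U$. With these generators listed computably, the structure $\A_Q$ from the proof of Corollary \ref{cor:monoid} is computable. So $G_2=G(\A_Q)$ is finitely presented and has solvable word problem.

The endomorphisms of $\A_Q$ are the injective maps $h_r(x)=rx$, for $r\in Q$. A surjective endomorphism of $G_2$ is conjugate to some $G(h_r)$. Its image is conjugate to $G(h_r(\A_Q))$, so $h_r$ is surjective, and hence an automorphism. Thus $G_2$ is Hopfian.

Suppose that $H\preceq_1G_2$ and $H\cong G_2$. Write generators of $H$ as words in the generators of $G_2$. These equations, together with the finitely many relators of $G_2$, have a solution in $H$, and this gives a retraction $G_2\to H$. By the Hopf property the retraction is injective, so $H=G_2$. By Theorem \ref{thm:known}(1), $G_2$ has a $\dS$ Scott sentence.

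Let $\bar g$ be a generating tuple of $G_2$. From a prime $p$ we can compute $G(h_p)(\bar g)$. This tuple is in the orbit of $\bar g$ if and only if $G(h_p)$ is an automorphism, that is, if and only if $p\in U$. So the complement of the orbit is not c.e. The orbit is therefore neither computable nor defined by a computable $\Pi^0_1$ formula. By Theorem \ref{thm:known}(2), $G_2$ has no computable $\dS$ Scott sentence.
\end{proof}

Our proof gives no control over finiteness properties beyond finite presentability.

\begin{question}
Does Theorem \ref{thm:main} hold with groups of type $F_\infty$ in place of finitely presented groups?
\end{question}

\end{document}
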